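\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Theo}{Theorem}
\newtheorem{Lemm}{Lemma}[section]
\newtheorem{Prop}{Proposition}[section]

\newcommand\R{\mathbb R}
\newcommand\Z{\m athbb Z}
\renewcommand\Z{\mathbb Z}
\newcommand\C{\mathbb C}
\newcommand\T{\mathbb T}
\newcommand\A{\mathcal A}
\newcommand\Ham{\mathcal H}
\newcommand\Lin{\mathcal L}
\newcommand\dd{\,\mathrm d}
\newcommand\Id{\mathrm{Id}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\osc}[2]{[\![#1]\!]_{#2}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}
\title{Exact controllability of the Schr\"odinger equation\\ by means of a single moving potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

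\begin{abstract}
We consider a quantum particle on the torus of dimension $d\ge2$, subject to one potential of fixed shape and strength, such as the Coulomb potential of a nucleus. The only control is the position of this potential. We show that a continuous motion of the potential brings the particle exactly, and in finite time, from any sufficiently regular state to any other, in particular from any eigenstate to any other. This gives a multidimensional counterpart to the theorem of Beauchard and Coron on the moving one-dimensional well.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Presentation of the system}

Let $d\ge2$ and $\T^d=\R^d/2\pi\Z^d$. We study a quantum particle on $\T^d$ which feels a single real potential $V$. This potential can be displaced, but neither its shape nor its strength can be changed. If $y(t)\in\R^d$ is its position at time $t$, the wave function obeys
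\begin{equation}\label{e.main}
i\partial_t\psi=-\Delta\psi+V(x-y(t))\,\psi,\qquad \psi(0)=\psi_0 .
\end{equation}
The path $y$ is the control. Throughout the paper, the Fourier coefficients of $V$ are assumed to satisfy
\begin{equation}\label{e.V}
\frac{C_V^{-1}}{(1+|k|)^{\sigma}}\le|\widehat V(k)|\le\frac{C_V}{(1+|k|)^{\sigma}}\quad\text{for }k\in\Z^d\setminus\{0\},
\qquad\text{where }\ \sigma>\max\Big(\frac d2,\,d-2\Big).
\end{equation}
The main example is the periodic Coulomb potential in dimension two or three, for which $\widehat V(k)=-Z/|k|^2$ with $Z\neq0$, and $\sigma=2$. The choice $\widehat V(k)=(1+|k|^2)^{-\sigma/2}$ gives examples in every dimension and with any finite degree of smoothness. Under \eqref{e.V}, the Hamiltonian $\Ham:=-\Delta+V$ is self-adjoint with domain $H^2(\T^d)$ and has compact resolvent.

System~\eqref{e.main} is a bilinear system seen in a moving frame. Indeed, when $y$ is smooth, $u(t,x):=\psi(t,x+y(t))$ solves
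\begin{equation}\label{e.gauge}
i\partial_tu=\Ham u+i\,\dot y(t)\cdot\nabla u .
\end{equation}
Up to a phase, this is the equation of an electron in a crystal driven by a spatially uniform electric field, in the velocity gauge.

Our question is that of exact controllability: given two states, for instance two eigenfunctions of $\Ham$, is there a path $y$ which turns the first one into the second one in finite time?

For bilinear Schr\"odinger equations in dimension one, this question is well understood. The obstruction of Ball, Marsden and Slemrod \cite{BMS} forces one to work with sufficiently regular states. For the moving infinite square well, a model proposed by Rouchon \cite{Rouchon}, Beauchard \cite{Beauchard} proved local exact controllability near the ground state, and Beauchard and Coron \cite{BC} proved exact controllability between eigenstates. Simpler proofs and global results for other couplings followed, see \cite{BL10,Nersesyan,MN}.

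These works solve a trigonometric moment problem, and they need a gap between the eigenvalues. Weyl's law rules out the required gap in higher dimension. For a three-dimensional well and a field of fixed direction, the linearized system is not even spectrally controllable in finite time \cite{BCKL}. The multidimensional results known to us are of four kinds: approximate controllability \cite{CMSB,Nersesyan,BCS,BP}; exact controllability in infinite time \cite{NN}; exact controllability for radial data, where the problem is again one-dimensional \cite{BL10,Moyano}; and local exact controllability with a control that is a function of both time and space \cite{Puel,BL17}. To our knowledge, exact controllability in finite time by finitely many real functions of time had not been obtained for a multidimensional Schr\"odinger equation of this type without such a symmetry.

Our starting point is the work of Dorsz and Glass \cite{DG} on point vortices. They first control $N$ vortices by $N$ others. They then let one vortex run quickly between the $N$ control positions, following Filippov \cite{Filippov}, and they remove the final error by a topological argument. We keep the principle that one fast actuator can stand for many. Here it stands for a whole probability density of copies of $V$. The averaging of a shaken potential is familiar in physics \cite{Henneberger,HRMB}, and oscillating actuators were used for the heat equation in \cite{CZ}.

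The last step of \cite{DG} is finite-dimensional and has to be replaced. We go from the density to the single potential in infinitely many stages. Each stage halves the spatial extent of the density, and a small correction then restores the final state exactly. Two points make this possible. The oscillations are chirped, so that they resonate with no transition frequency and the propagators converge in operator norm. Moreover, the directions used for the correction are shared in time together with the density, so that the linearized system remains controllable at every stage. Estimates uniform in the time frequency are central to the averaging along irregular curves of Catellier and Gubinelli \cite{CG}. The repeated refinement under an exact constraint is in the spirit of convex integration, where time-sharing by one moving structure also appears in \cite{BCK}.

\subsection{Main result}

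Let $X$ be the Banach algebra of functions on $\T^d$ such that
\[
\|f\|_X:=\sum_{k\in\Z^d}(1+|k|)^\sigma|\widehat f(k)|<\infty .
\]
It contains $H^s(\T^d)$ for $s>\sigma+d/2$. We fix an integer $M$ with $2M>\sigma+d/2$. By a \emph{solution} of \eqref{e.main} we mean a function $\psi\in C([0,T];H^1)\cap C^1([0,T];H^{-1})$ that satisfies the equation. Solutions conserve the $L^2$ norm, hence they are unique.

\begin{Theo}\label{t.main}
Assume \eqref{e.V}, and let $\psi_0,\psi_1\in D(\Ham^M)\cup X$ satisfy $\|\psi_0\|_{L^2}=\|\psi_1\|_{L^2}=1$. Then there exist $T>0$ and $y\in C([0,T];\R^d)$, with $y(0)=y(T)=0$, such that \eqref{e.main} has a solution on $[0,T]$ and
\[
\psi(T)=\psi_1 .
\]
\end{Theo}

The theorem applies to all eigenfunctions of $\Ham$, whatever their multiplicities, and to all smooth states. For the three-dimensional Coulomb potential one can take $M=2$. Since $V$ may be singular and $y$ is rough, the existence of the solution is part of the conclusion.

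The time $T$ cannot be arbitrary in general, because $\|\psi(T)-e^{iT\Delta}\psi_0\|_{L^2}\le T\|V\|_{L^\infty}$ when $V$ is bounded. Near the constant state, however, any time is enough.

\begin{Theo}\label{t.local}
Assume \eqref{e.V} and let $T>0$. There is $\delta>0$ with the following property. If $a,b\in X$ have unit $L^2$ norm and satisfy $\|a-1\|_X<\delta$ and $\|b-1\|_X<\delta$, then there exist $\beta\in\R$ and $y\in C([0,T];\R^d)$, with $y(0)=y(T)=0$, such that \eqref{e.main} has a solution $\psi\in C([0,T];X)$ with $\psi(0)=a$ and $\psi(T)=e^{i\beta}b$.
\end{Theo}

Our paths are only continuous, so the coefficient $\dot y$ in \eqref{e.gauge} is a distribution. We do not settle the problem for $\dot y\in L^1$, nor for a well with infinite walls. Note that for $\sigma>d$ the potential is continuous and \eqref{e.main} is well posed in $L^2$, with continuous dependence on $y\in C([0,T];\R^d)$. In that case our trajectories are uniform limits in $L^2$ of trajectories driven by smooth controls.

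\subsection{Notations}

The torus carries the Lebesgue measure of total mass one. We write $e_k(x)=e^{ik\cdot x}$ and $\langle k\rangle=1+|k|$. For $s\ge0$, $\A^s$ is the space of scalar or vector-valued functions with
\[
\|f\|_s:=\sum_k\langle k\rangle^s|\widehat f(k)|<\infty .
\]
Thus $X=\A^\sigma\subset H^1\cap L^\infty$ and $\A^1\subset C^1$. We have $\|fg\|_s\le\|f\|_s\|g\|_s$, and $e^{it\Delta}$ is an isometry of $\A^s$. The subspace of $X$ made of functions with zero mean is denoted by $X_0$ and is regarded as a real Banach space. We abbreviate $L^1(0,T;\A^s)$ to $L^1\A^s$.

We shall use the following standard fact. If $\sigma'>\max(d/2,d-2)$, the Hausdorff--Young inequality gives an exponent $p\ge2$, $p>d/2$, such that $\|f\|_{L^p}\le C\sup_k\langle k\rangle^{\sigma'}|\widehat f(k)|$. By the H\"older and Sobolev inequalities, there is then $\theta<2$ such that
\begin{equation}\label{e.mult}
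\|fu\|_{L^2}\le C\|f\|_{L^p}\|u\|_{H^\theta}.
\end{equation}
By duality and interpolation, multiplication by $f\in L^p$ is also bounded from $H^1$ to $H^{-1}$.

Adding a constant to $V$ changes the solutions only by a phase factor. We therefore assume that $\widehat V(0)=0$, except in the last step of the proof of Theorem~\ref{t.main}.

\subsection{Organization of the paper}

Section~\ref{s.cloud} deals with an easier problem, in which the control is a probability density of copies of $V$. We treat states close to a constant in Subsection~\ref{s.simple}, general states of $X$ in Subsection~\ref{s.general}, and states of $D(\Ham^M)$ in Subsection~\ref{s.variant}.

Section~\ref{s.single} returns to one copy of $V$. The oscillating control is built in Subsection~\ref{s.osc}. It gives approximate controllability in Subsection~\ref{s.approx}, and Theorems~\ref{t.main} and~\ref{t.local} are proved in Subsection~\ref{s.exact}.

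\section{Controllability by means of a cloud of potentials}\label{s.cloud}

A \emph{density} is a nonnegative element of $\A^0$ with mean one. A \emph{cloud} on a time interval $I$ is a continuous map $\mu:I\to\A^0$, $t\mapsto\mu_t$, whose values are densities. The auxiliary control system is
\begin{equation}\label{e.cloud}
i\partial_t\psi=-\Delta\psi+(V*\mu_t)\,\psi .
\end{equation}
System~\eqref{e.main} corresponds formally to $\mu_t=\delta_{y(t)}$.

Equation~\eqref{e.cloud} makes sense with $\mu$ replaced by any real $f\in C([0,T];\A^0)$, since $\|V*f_t\|_X\le C_V\|f_t\|_0$. Its propagator from time $0$ to time $t$ is $U_f(t)=e^{it\Delta}P_f(t)$, where
\begin{equation}\label{e.P}
P_f'=B_fP_f,\qquad P_f(0)=\Id,\qquad B_f(t):=-i\,e^{-it\Delta}\,(V*f_t)\,e^{it\Delta}.
\end{equation}
Derivatives and integrals of operators are taken in the strong sense. The operator $U_f(t)$ preserves the $L^2$ norm. The Dyson series shows that
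\begin{equation}\label{e.Pbound}
\|P_f(t)^{\pm1}\|_{\Lin(X)}\le\exp\big(C_V\|f\|_{L^1\A^0}\big).
\end{equation}
It also shows that $f\mapsto U_f(T)\in\Lin(X)$ is smooth for the norm of $L^1\A^0$, and that each of its derivatives is bounded on bounded sets.

\subsection{A simple case: states close to a constant}\label{s.simple}

Fix $T>0$. For $h\in X_0$, define a real potential $W_h$ with zero mean and a real vector field $\phi_h$ with zero mean by
\[
W_h(t):=i\,e^{it\Delta}h-i\,e^{-it\Delta}\overline h,\qquad
\widehat{\phi_h}(t,k):=\frac{ik\,\widehat{W_h}(t,k)}{|k|^2\,\widehat V(k)}\quad(k\ne0).
\]
They depend $\R$-linearly on $h$, and $-V*\div\phi_h=W_h$. By the lower bound in \eqref{e.V},
\begin{equation}\label{e.phi}
\phi_h(t)=\sum_{l\neq0}\big(\alpha_le^{-i|l|^2t}+\alpha'_le^{i|l|^2t}\big)e_l
\qquad\text{with}\qquad\sum_{l\neq 0}\langle l\rangle\big(|\alpha_l|+|\alpha'_l|\big)\le C\|h\|_X .
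\end{equation}
In particular $\phi_h\in C([0,T];\A^1)$.

Let $a,b\in X$ with $\widehat b(0)\ne0$. The projection $\Pi_bf:=f-\big(\widehat f(0)/\widehat b(0)\big)b$ maps $X$ onto $X_0$ and has kernel $\C b$. Given a cloud $\mu$ and a real weight $\chi\in C([0,T];\A^1)$, we define the endpoint map
\begin{equation}\label{e.F}
F_{\mu,\chi}:X_0\to X_0,\qquad F_{\mu,\chi}(h):=\Pi_b\,U_{\mu-\div(\chi\phi_h)}(T)\,a .
\end{equation}
The perturbation $-\div(\chi\phi_h)$ does not change the total mass, and it is supported where $\chi$ is. We say that the pair $(\mu,\chi)$ is \emph{exact} if $F_{\mu,\chi}(0)=0$ and $DF_{\mu,\chi}(0)$ is an isomorphism of $X_0$. The first condition means that $U_\mu(T)a\in\C b$.

\begin{Prop}\label{p.local}
There is $\delta\in(0,1)$, depending on $T$, such that if $\|a-1\|_X<\delta$ and $\|b-1\|_X<\delta$, then there is a cloud $\mu\ge1/2$ on $[0,T]$ for which $(\mu,1)$ is exact.
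\end{Prop}

\begin{proof}
Take first $a=b=1$ and $\mu=\chi=1$. Since $V*1=0$, the solution is $\psi\equiv1$, and $F_{1,1}(0)=0$. Duhamel's formula gives
\[
DF_{1,1}(0)h=-i\int_0^Te^{i(T-t)\Delta}W_h(t)\dd t
=e^{iT\Delta}\Big(Th-\int_0^Te^{-2it\Delta}\,\overline h\dd t\Big).
\]
On the mode $k\ne0$, the last integral acts on $\overline h$ as a multiplier of modulus
\[
\frac{|\sin(|k|^2T)|}{|k|^2}\le T\sup_{s\ge T}\frac{|\sin s|}{s}<T .
\]
Hence $DF_{1,1}(0)$ is invertible on $X_0$, by a Neumann series.

The quantity $F_{1,1}(h)$ is a smooth function of $(h,a,b)$ near $(0,1,1)$. For $a$ and $b$ close to $1$, the implicit function theorem provides a small $h_*$ such that $F_{1,1}(h_*)=0$ and $DF_{1,1}(h_*)$ is invertible. Put $\mu:=1-\div\phi_{h_*}$. Then $\mu\ge1/2$ if $\delta$ is small enough, and $F_{\mu,1}(h)=F_{1,1}(h_*+h)$.
\end{proof}

\subsection{The general case: approaching a constant}\label{s.general}

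We now bring an arbitrary state of $X$ close to a constant. The use of weak resonant controls and of their Lie brackets is classical, see for instance \cite{Chambrion,BCS}. We give a direct proof, because the spectrum is highly degenerate and we need convergence in $X$.

\begin{Prop}\label{p.global}
Let $a\in X$ with $\|a\|_{L^2}=1$, and let $\delta>0$. There exist clouds $\mu^1,\dots,\mu^J$ on $[0,2\pi]$ and $\beta\in\R$ such that
\[
\big\|U_{\mu^J}(2\pi)\cdots U_{\mu^1}(2\pi)\,a-e^{i\beta}\big\|_X<\delta .
\]
\end{Prop}

\begin{proof}
Let $\mathcal S$ be the closure, in the norm of $\Lin(X)$, of the set of finite products of operators $U_\mu(2\pi)$, where $\mu$ is a cloud on $[0,2\pi]$. It is a closed semigroup whose elements preserve the $L^2$ norm. Set
\[
\mathfrak g:=\{A\in\Lin(X)\ :\ e^{tA}\in\mathcal S\ \text{ for all }t\in\R\}.
\]
The Lie product formula and the commutator formula hold in the Banach algebra $\Lin(X)$, so $\mathfrak g$ is a real Lie algebra. Its elements are skew-symmetric for the scalar product of $L^2$. Let $\mathfrak g_\C:=\mathfrak g+i\mathfrak g$. Stars will denote adjoints for this scalar product.

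\step{1. Resonant transitions.} For $m\in\Z^d\setminus\{0\}$, define $E_m$ by $E_me_l=e_{l+m}$ if $l\cdot m=0$, and $E_me_l=0$ otherwise. For $\zeta\in\C$ and $\varepsilon\in\R$ small enough, the formula
\[
\mu_t=1+\frac\varepsilon\pi\operatorname{Re}\Big(\zeta\,e^{-i|m|^2t}\,\frac{e_m}{\widehat V(m)}\Big)
\]
defines a cloud. We have $e^{2\pi i\Delta}=\Id$ and $|l+m|^2-|l|^2-|m|^2=2\,l\cdot m$. Hence \eqref{e.P} gives
\[
U_\mu(2\pi)=\Id-i\varepsilon\big(\zeta E_m+\overline\zeta E_m^*\big)+O(\varepsilon^2)\quad\text{in }\Lin(X).
\]
Taking $\varepsilon=t/n$ and the $n$th power, we find $-i(\zeta E_m+\overline\zeta E_m^*)\in\mathfrak g$. Therefore $E_m$ and $E_m^*$ belong to $\mathfrak g_\C$. So does the diagonal operator $D_m:=[E_m^*,E_m]$, which is given by
\[
D_me_l=d_m(l)\,e_l,\qquad d_m(l)=\mathbf 1_{\{l\cdot m=0\}}-\mathbf 1_{\{l\cdot m=|m|^2\}} .
\]

\step{2. Isolating one transition.} Fix $k\ne0$, and let $S\in\mathfrak g_\C$ be of the form $Se_l=s(l)e_{l+k}$. The commutator $[S,D_m]$ has the same form, with $s(l)$ multiplied by $c(l):=d_m(l)-d_m(l+k)$. Assume that $0<|k\cdot m|<|m|^2$. Then the four numbers $0$, $|m|^2-k\cdot m$, $|m|^2$ and $-k\cdot m$ are distinct. We have $c(l)=1$ when $l\cdot m$ is one of the first two, $c(l)=-1$ when it is one of the last two, and $c(l)=0$ otherwise. Consequently the operation
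\[
S\longmapsto\tfrac12\big([S,D_m]+[[S,D_m],D_m]\big)
\]
stays in $\mathfrak g_\C$ and multiplies $s$ by the indicator function of $\{l:\ l\cdot m\in\{0,|m|^2-k\cdot m\}\}$.

Let $v\in\Z^d$ with $k\cdot v\ne0$, and let $q$ be an integer with $q|v|^2>|k\cdot v|$. Applying the operation with $m=qv$ and then with $m=2qv$ multiplies $s$ by the indicator function of $\{l\cdot v=0\}$. We start from $S=E_k$ and do this for $d$ linearly independent vectors $v$. We obtain that $\mathfrak g_\C$ contains the rank-one operator $R_k$ defined by $R_ke_0=e_k$ and $R_ke_l=0$ for $l\ne0$.

Write $R_k=A+iB$ with $A,B\in\mathfrak g$. Then $R_k^*=-A+iB$, and for every $\zeta\in\C$,
\[
\zeta R_k-\overline\zeta R_k^*=2(\operatorname{Re}\zeta)A-2(\operatorname{Im}\zeta)B\in\mathfrak g .
\]

\step{3. Conclusion.} The operator $\exp(\zeta R_k-\overline\zeta R_k^*)\in\mathcal S$ is a rotation of the span of $e_0$ and $e_k$, and it fixes the other modes. Given any vector, $\zeta$ can be chosen so that the $k$th coefficient of its image vanishes. We do so successively for all $k$ with $0<|k|\le L$. This sends $a$ to $c+a_L$, where $c\in\C$ and $a_L=\sum_{|k|>L}\widehat a(k)e_k$. As $L\to\infty$, we have $\|a_L\|_X\to0$ and $|c|^2=1-\|a_L\|_{L^2}^2\to1$. The result follows from the definition of $\mathcal S$.
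\end{proof}

\subsection{A variant: a cloud emerging from a point}\label{s.variant}

The eigenfunctions of $\Ham$ inherit a singularity from $V$ and need not belong to $X$. We remove this singularity by spreading the potential very gently.

Let $\rho\in C_c^\infty(\R^d)$ be nonnegative, of integral one, and supported in the unit ball. For $r>0$, let $\rho_r$ be the density on $\T^d$ with Fourier coefficients $\widehat\rho(rk)$. It is supported in the ball of center $0$ and radius $r$.

\begin{Prop}\label{p.variant}
Let $r(t)=e^{-1/t}$ and $\mu_t=\rho_{r(t)}$ for $t\in(0,1]$. For every $\psi_0\in D(\Ham^M)$, there is
\[
\psi\in C([0,1];H^1)\cap C((0,1];X)
\]
which solves \eqref{e.cloud} on $(0,1]$ and satisfies $\psi(0)=\psi_0$.
\end{Prop}

\begin{proof}
We show that the solution is regular in time, and deduce regularity in space at positive times.

\step{1. Bounds on the potential.} Put $V_t=V*\mu_t$ for $t>0$, and $V_0=V$. Choose $\eta\in(0,1)$ with $\sigma-\eta>\max(d/2,d-2)$. For $n\ge1$ we have $|(\xi\cdot\nabla)^n\widehat\rho(\xi)|\le C_n|\xi|^\eta$. Since $\dot r=r/t^2$, it follows that for $j\ge1$,
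\[
|\partial_t^j\widehat{V_t}(k)|\le C_j\,t^{-2j}e^{-\eta/t}\langle k\rangle^{\eta-\sigma}.
\]
For $\varepsilon\in(0,1)$, the potential $V_t^\varepsilon:=V_t*\rho_\varepsilon$ is therefore smooth on $[0,1]\times\T^d$, and all its time derivatives vanish at $t=0$. By \eqref{e.mult}, multiplication by $\partial_t^jV_t^\varepsilon$ is bounded from $H^\theta$ to $L^2$ for each $j\ge0$, uniformly in $t$ and $\varepsilon$, where $\theta<2$. In particular,
\begin{equation}\label{e.ell}
\|u\|_{H^2}\le C\big(\|(-\Delta+V_t^\varepsilon)u\|_{L^2}+\|u\|_{L^2}\big).
\end{equation}
In this proof, constants do not depend on $\varepsilon$.

\step{2. A regularized problem.} Let $\Ham_\varepsilon=-\Delta+V_0^\varepsilon$, and fix $\Lambda$ such that $\Ham+\Lambda\ge1$ and $\Ham_\varepsilon+\Lambda\ge1$ for all $\varepsilon$. As $V_0^\varepsilon\to V$ in $L^p$, the resolvent identity and \eqref{e.mult} show that $(\Ham_\varepsilon+\Lambda)^{-1}\to(\Ham+\Lambda)^{-1}$ in $\Lin(L^2)$. Choose smooth functions $f_\varepsilon$ which converge to $(\Ham+\Lambda)^M\psi_0$ in $L^2$, and set
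\[
\psi_0^\varepsilon:=(\Ham_\varepsilon+\Lambda)^{-M}f_\varepsilon .
\]
These functions are smooth, they converge to $\psi_0$ in $L^2$, and $\|\Ham_\varepsilon^j\psi_0^\varepsilon\|_{L^2}\le C$ for $j\le M$. Let $\psi^\varepsilon$ be the smooth solution of the Schr\"odinger equation with potential $V_t^\varepsilon$ and initial value $\psi_0^\varepsilon$.

\step{3. Uniform estimates.} The functions $u_j:=\partial_t^j\psi^\varepsilon$ satisfy $u_j(0)=(-i\Ham_\varepsilon)^j\psi_0^\varepsilon$ and
\begin{equation}\label{e.uj}
iu_{j+1}=i\partial_tu_j=(-\Delta+V_t^\varepsilon)u_j+\sum_{n=1}^j\binom jn(\partial_t^nV_t^\varepsilon)\,u_{j-n}.
\end{equation}
Let $Q(t)=\sum_{j\le M}\|u_j(t)\|_{L^2}$. From \eqref{e.ell} and \eqref{e.uj}, an induction on $j$ gives $\|u_j\|_{H^2}\le CQ$ for $j\le M-1$. The $L^2$ estimate for the evolution equation \eqref{e.uj} then gives $Q(t)\le C+C\int_0^tQ$. Hence $Q\le C$ on $[0,1]$. In particular $\psi^\varepsilon$ is bounded in $H^2$ and Lipschitz in time with values in $L^2$, uniformly in $\varepsilon$.

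Fix $\tau>0$. On $[\tau,1]\times\T^d$, all derivatives of $V^\varepsilon$ are bounded uniformly in $\varepsilon$. We read \eqref{e.uj} as an equation for $\Delta u_j$. An induction on $n\le M$ shows that $u_j$ is bounded in $L^\infty(\tau,1;H^{2n})$ for $j\le M-n$. Thus $\psi^\varepsilon$ is bounded in $L^\infty(\tau,1;H^{2M})$.

\step{4. Passage to the limit.} The embeddings $H^2\subset H^1$ and $H^{2M}\subset X$ are compact. By Ascoli's theorem, a subsequence of $\psi^\varepsilon$ converges in $C([0,1];H^1)$ and in $C([\tau,1];X)$ for every $\tau>0$. Its limit has the required properties.
\end{proof}

\section{Reduction to a single potential}\label{s.single}

\subsection{A single oscillating control}\label{s.osc}

We measure oscillations uniformly with respect to the time frequency. For a continuous scalar function $g$ on $[0,T]$, and for $f\in C([0,T];\A^s)$, set
\[
[g]:=\sup_{t\in[0,T],\ \omega\in\R}\Big|\int_0^te^{i\omega\tau}g(\tau)\dd\tau\Big|,
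\qquad
\osc fs:=\sum_k\langle k\rangle^s\,[\widehat f(\cdot,k)] .
\]
Clearly $\osc fs\le\|f\|_{L^1\A^s}$.

Let $z\in C([0,T];\R^d)$ and $r>0$. We say that a cloud $\mu$ is \emph{carried by $B(z,r)$} if each $\mu_t$ vanishes outside the projection on $\T^d$ of the closed ball of center $z(t)$ and radius $r$. Every cloud is carried by $B(0,\pi\sqrt d)$.

The first lemma is the time-sharing construction of \cite{Filippov,DG}, with one change. A periodic oscillation would resonate with some frequency $\omega$, so we let its frequency grow linearly in time.

\begin{Lemm}\label{l.share}
Let $N$ be a cloud on $[0,T]$ carried by $B(z,r)$. Let $G_1,\dots,G_J$ be continuous complex functions on $[0,T]\times\T^d$, and put $\langle G_j\rangle(t)=\int G_j(t,x)N_t(x)\dd x$. For every $\varepsilon>0$, there is $y\in C([0,T];\R^d)$ such that $y(0)=z(0)$, $y(T)=z(T)$, $|y-z|\le r$ and
\[
\big[\,G_j(\cdot,y(\cdot))-\langle G_j\rangle\,\big]\le\varepsilon\qquad\text{for }j=1,\dots,J .
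\]
\end{Lemm}

\begin{proof}
Let $B\subset\R^d$ be the closed ball of center $0$ and radius $r$. Put $\widetilde G_j(t,\xi)=G_j(t,z(t)+\xi)$ for $\xi\in B$, and let $\varepsilon'>0$. By uniform continuity, we can divide $[0,T]$ into finitely many intervals $[t_l,t_{l+1}]$ on which $\langle G_j\rangle$ and $\widetilde G_j(\cdot,\xi)$ vary by at most $\varepsilon'$, for all $j$ and $\xi$.

\step{1. Choice of the loops.} Fix $l$. There are finitely many points $\xi_p\in B$ and weights $w_p\ge0$ of sum one such that $\sum_pw_p\widetilde G_j(t_l,\xi_p)$ is within $\varepsilon'$ of $\langle G_j\rangle(t_l)$ for all $j$. Let $\gamma_l:\R\to B$ be a continuous $1$-periodic loop with $\gamma_l(0)=0$. We let it rest at each $\xi_p$ for a time close to $w_p$ and travel along segments during the short remaining time, so that
\[
\Big|\int_0^1\widetilde G_j(t_l,\gamma_l(\vartheta))\dd\vartheta-\langle G_j\rangle(t_l)\Big|\le2\varepsilon'\qquad\text{for all }j.
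\]

\step{2. Definition of the path.} For an integer $n\geq1$, set
\[
y(t):=z(t)+\gamma_l(ns^2),\qquad s=\frac{t-t_l}{t_{l+1}-t_l},\qquad t\in[t_l,t_{l+1}].
\]
This path is continuous, it equals $z$ at each $t_l$, and $|y-z|\le r$. On $[t_l,t_{l+1}]$, the function $G_j(t,y(t))-\langle G_j\rangle(t)$ is within $4\varepsilon'$ of $g_{j,l}(ns^2)$, where $g_{j,l}$ is the continuous periodic function $\widetilde G_j(t_l,\gamma_l(\cdot))$ minus its mean.

\step{3. Estimate.} Fresnel integrals are bounded. Completing the square, we get for every integer $q\ne0$
\[
\sup_{\omega\in\R,\ s\in[0,1]}\Big|\int_0^se^{i(\omega\tau+2\pi qn\tau^2)}\dd\tau\Big|\le\frac C{\sqrt{|q|\,n}} .
\]
Each $g_{j,l}$ is a uniform limit of trigonometric polynomials with zero mean. Hence $\int_0^se^{i\omega\tau}g_{j,l}(n\tau^2)\dd\tau$ tends to zero as $n\to\infty$, uniformly in $\omega$ and $s$. The quantity to be estimated is therefore at most $4\varepsilon'T+o(1)$. We choose $\varepsilon'$ small, and then $n$ large.
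\end{proof}

We use this lemma to replace a cloud by a narrower one which moves fast. We call \emph{configuration} a quadruple $(z,r,\mu,\chi)$ such that
\begin{itemize}
\item $z\in C([0,T];\R^d)$ satisfies $z(0)=z(T)=0$, and $\mu$ is a cloud carried by $B(z,r)$;
\item $\chi\in C([0,T];\A^1)$ is real, and $|\chi|+|\nabla\chi|\le K\mu$ on $[0,T]\times\T^d$ for some constant $K$.
\end{itemize}
The second condition ensures that the perturbations used in \eqref{e.F} keep $\mu$ nonnegative when $h$ is small.

\begin{Lemm}\label{l.split}
Let $(z,r,\mu,\chi)$ be a configuration. There exist a constant $K'$ and a sequence of configurations $(z_n,r/2,\nu_n,\chi_n)$ such that, for all $n$,
\begin{gather}
|z_n-z|\le\tfrac32r,\qquad|\chi_n|+|\nabla\chi_n|\le K'\nu_n,\qquad
\|\nu_n\|_{L^1\A^0}+\|\chi_n\|_{L^1\A^1}\le K',\label{e.split1}\\
\text{and}\qquad\osc{\nu_n-\mu}0+\osc{\chi_n-\chi}1\longrightarrow0\quad\text{as }n\to\infty .\label{e.split2}
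\end{gather}
\end{Lemm}

\begin{proof}
The idea is to cut $\mu$ into small pieces and to show one piece at a time.

\step{1. The pieces.} Choose two smooth densities $\kappa$ and $\widetilde\kappa$, supported in the ball of center $0$ and radius $r/2$, such that $\widetilde\kappa+|\nabla\widetilde\kappa|\le C_0\kappa$. It suffices to take $\kappa$ positive on the support of $\widetilde\kappa$. Write $\kappa_y=\kappa(\cdot-y)$ and $\widetilde\kappa_y=\widetilde\kappa(\cdot-y)$. The formula
\[
N_t(y):=\int\mu_t\,\kappa_y\dd x
\]
defines a cloud $N$, in the variable $y$, which is carried by $B(z,3r/2)$. For $\eta\in(0,1]$, set
\[
\nu^\eta(t,y):=\frac{(\mu_t+\eta)\,\kappa_y}{N_t(y)+\eta}\in\A^0,\qquad
\chi^\eta(t,y):=\frac{\chi_t\,\widetilde\kappa_y}{N_t(y)+\eta}\in\A^1 .
\]
Both depend continuously on $(t,y)\in[0,T]\times\T^d$. The function $\nu^\eta(t,y)$ is a density supported in the ball of center $y$ and radius $r/2$. Moreover, as functions of $x$,
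\begin{equation}\label{e.dom}
|\chi^\eta(t,y)|+|\nabla\chi^\eta(t,y)|\le KC_0\,\nu^\eta(t,y).
\end{equation}

\step{2. Their averages.} Brackets will denote integration against $N_t(y)\dd y$. Since $N_t/(N_t+\eta)\le1$, we have the following bounds, which do not depend on $\eta$:
\begin{equation}\label{e.L1}
\big\langle\|\nu^\eta\|_0\big\rangle(t)\le(\|\mu_t\|_0+1)\|\kappa\|_0,\qquad
\big\langle\|\chi^\eta\|_1\big\rangle(t)\le\|\chi_t\|_1\|\widetilde\kappa\|_1 .
\end{equation}
From $\mu_t=\int\mu_t\kappa_y\dd y$ and $\chi_t=\int\chi_t\widetilde\kappa_y\dd y$, we obtain
\[
\|\langle\nu^\eta\rangle(t)-\mu_t\|_0+\|\langle\chi^\eta\rangle(t)-\chi_t\|_1
\le\eta\|\kappa\|_0+\int\frac\eta{N_t(y)+\eta}\big(\|\mu_t\kappa_y\|_0+\|\chi_t\widetilde\kappa_y\|_1\big)\dd y .
\]
If $N_t(y)=0$, the nonnegative function $\mu_t\kappa_y$ vanishes identically. So does $\chi_t\widetilde\kappa_y$, which is bounded by $KC_0\mu_t\kappa_y$. The integrand thus tends to zero with $\eta$ at every $(t,y)$. By dominated convergence,
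\begin{equation}\label{e.eta}
\|\langle\nu^\eta\rangle-\mu\|_{L^1\A^0}+\|\langle\chi^\eta\rangle-\chi\|_{L^1\A^1}\longrightarrow0\quad\text{as }\eta\to0 .
\end{equation}

\step{3. Time-sharing.} Take $\eta=1/n$. The ranges of $\nu^\eta$ and $\chi^\eta$ are compact in $\A^0$ and $\A^1$ respectively. So there is $L$ such that the modes $|k|>L$ contribute at most $1/n$ to $\|\nu^\eta(t,y)\|_0+\|\chi^\eta(t,y)\|_1$, for all $(t,y)$.

We apply Lemma~\ref{l.share} to the cloud $N$ and to the following finite family of functions of $(t,y)$: the Fourier coefficients of $\nu^\eta$ and $\chi^\eta$ with $|k|\le L$, and the two norms $\|\nu^\eta\|_0$ and $\|\chi^\eta\|_1$. Let $z_n$ be the resulting path, and put
\[
\nu_n(t):=\nu^\eta(t,z_n(t)),\qquad\chi_n(t):=\chi^\eta(t,z_n(t)).
\]
If $\varepsilon$ is small enough in Lemma~\ref{l.share}, then
\[
\osc{\nu_n-\langle\nu^\eta\rangle}0+\osc{\chi_n-\langle\chi^\eta\rangle}1\le\frac{2T+1}n,
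\]
and $\|\nu_n\|_{L^1\A^0}$, $\|\chi_n\|_{L^1\A^1}$ exceed the time integrals of the left-hand sides in \eqref{e.L1} by at most $1$. Now \eqref{e.split1} follows from \eqref{e.dom} and \eqref{e.L1}, and \eqref{e.split2} follows from \eqref{e.eta}.
\end{proof}

\subsection{Approximate controllability}\label{s.approx}

\subsubsection{Statements}

A single potential can imitate any cloud, in operator norm.

\begin{Prop}\label{p.approx}
Let $\mu$ be a cloud on $[0,T]$ carried by $B(0,r)$, and let $\varepsilon>0$. There exist $y\in C([0,T];\R^d)$, with $y(0)=y(T)=0$ and $|y|\le3r$, and operators $U^y(t)\in\Lin(X)$, such that
\[
\sup_{t\in[0,T]}\|U^y(t)-U_\mu(t)\|_{\Lin(X)}\le\varepsilon .
\]
For every $a\in X$, the function $U^y(\cdot)a$ belongs to $C([0,T];X)$ and solves \eqref{e.main} with initial value $a$.
\end{Prop}

Together with Section~\ref{s.cloud}, this will give the following result.

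\begin{Prop}\label{p.reach}
Let $\psi_0\in D(\Ham^M)\cup X$ with $\|\psi_0\|_{L^2}=1$, and let $\delta>0$. There exist $T>0$, $\beta\in\R$ and $y\in C([0,T];\R^d)$, with $y(0)=y(T)=0$, such that \eqref{e.main} has a solution with $\psi(T)\in X$ and $\|\psi(T)-e^{i\beta}\|_X<\delta$.
\end{Prop}

\subsubsection{Proof of Proposition~\ref{p.approx}}

We need two lemmas. The first one explains the choice of $\osc\cdot0$.

\begin{Lemm}\label{l.stab}
Let $f,g\in C([0,T];\A^0)$ be real, with norms at most $R$ in $L^1\A^0$. Then
\[
\sup_{t\in[0,T]}\|U_f(t)-U_g(t)\|_{\Lin(X)}\le C_R\,\osc{f-g}0,
\]
where $C_R$ depends only on $R$ and $C_V$.
\end{Lemm}

\begin{proof}
Put $D(t)=\int_0^t(B_f-B_g)\dd\tau$. For $l\in\Z^d$,
\[
D(t)e_l=-i\sum_k\widehat V(k)\Big(\int_0^te^{i(|k+l|^2-|l|^2)\tau}\,(\widehat f-\widehat g)(\tau,k)\dd\tau\Big)e_{k+l}.
\]
Since $\langle k+l\rangle\le\langle k\rangle\langle l\rangle$, we get $\|D(t)e_l\|_X\le C_V\osc{f-g}0\|e_l\|_X$. As $X$ is a weighted $\ell^1$ space, this means that $\|D(t)\|_{\Lin(X)}\le C_V\osc{f-g}0$.

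By \eqref{e.P}, $(P_g^{-1}P_f)'=P_g^{-1}D'P_f$. An integration by parts gives
\[
P_g^{-1}(t)P_f(t)-\Id=P_g^{-1}(t)D(t)P_f(t)+\int_0^tP_g^{-1}\big(B_gD-DB_f\big)P_f\dd\tau .
\]
We conclude by \eqref{e.Pbound} and by the bounds $\|B_f(t)\|\le C_V\|f_t\|_0$ and $\|B_g(t)\|\le C_V\|g_t\|_0$.
\end{proof}

The second lemma passes to the limit when the clouds shrink to a point.

\begin{Lemm}\label{l.limit}
Let $(z^j,2^{-j}r,\mu^j,\chi^j)$, $j\ge0$, be configurations such that $z^0=0$ and
\begin{equation}\label{e.cauchy}
|z^{j+1}-z^j|\le\tfrac32\,2^{-j}r,\qquad
\sup_{t\in[0,T]}\|U_{\mu^{j+1}}(t)-U_{\mu^j}(t)\|_{\Lin(X)}\le2^{-j-1}\varepsilon .
\end{equation}
Then $z^j$ converges uniformly to a path $y$, and $U_{\mu^j}(t)$ converges in $\Lin(X)$, uniformly in $t$, to an operator $U^y(t)$. These limits satisfy the conclusions of Proposition~\ref{p.approx} with $\mu=\mu^0$.
\end{Lemm}

\begin{proof}
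The convergences and the bounds follow by summing \eqref{e.cauchy}. The cloud $\mu^j$ is carried by $B(y,2^{2-j}r)$. Since $V\in L^2$ and translations are continuous on $L^2$,
\[
V*\mu_t^j=\int V(\cdot-x)\,\mu_t^j(x)\dd x\longrightarrow V(\cdot-y(t))\quad\text{in }L^2,\text{ uniformly in }t.
\]
For $a\in X$, the functions $U_{\mu^j}(\cdot)a$ converge in $C([0,T];X)$, and $X\subset H^1\cap L^\infty$. Hence the right-hand side of \eqref{e.cloud} converges in $C([0,T];H^{-1})$ to that of \eqref{e.main}.
\end{proof}

To prove Proposition~\ref{p.approx}, we start from the configuration $(0,r,\mu,0)$ and apply Lemma~\ref{l.split} repeatedly. At each stage, Lemma~\ref{l.stab} shows that \eqref{e.cauchy} holds if $n$ is chosen large enough. Lemma~\ref{l.limit} gives the result. \qed

\subsubsection{Proof of Proposition~\ref{p.reach}}

All our paths start and end at $0$, so paths and solutions can be concatenated.

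\step{1. The case $\psi_0\in X$.} Take the clouds $\mu^1,\dots,\mu^J$ given by Proposition~\ref{p.global}. Apply Proposition~\ref{p.approx} to each of them, with $\varepsilon$ small enough, and concatenate the $J$ paths.

\step{2. The case $\psi_0\in D(\Ham^M)$.} By the first step, it is enough to steer $\psi_0$ to some element of $X$. Let $\mu$, $r(t)$ and $\psi$ be as in Proposition~\ref{p.variant}, and put $t_j=2^{-j}$. We construct $y$ on the intervals $I_j=[t_{j+1},t_j]$, successively for $j=0,1,2,\dots$

Suppose that $y$ is defined on $[t_j,1]$, and that the solution operators of \eqref{e.main} from time $t_j$ to the times $t\in[t_j,1]$ are bounded in $\Lin(X)$ by a constant $C_j\ge1$. For $j=0$ we take $y(1)=0$ and $C_0=1$. On $I_j$, the cloud $\mu$ is carried by $B(0,r(t_j))$. We define $y$ on $I_j$ by Proposition~\ref{p.approx}, applied on this interval with
\[
\varepsilon=\frac{2^{-j}}{C_j\,\|\psi(t_{j+1})\|_X}.
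\]
The induction can then be continued. Since $|y|\le3r(t_j)$ on $I_j$, the path extends continuously to $[0,1]$ with $y(0)=0$.

Let $\psi^j$ be equal to $\psi$ on $[0,t_j]$, and to the solution of \eqref{e.main} issued from $\psi(t_j)$ on $[t_j,1]$. The difference $\psi^{j+1}-\psi^j$ vanishes on $[0,t_{j+1}]$. By the choice of $\varepsilon$, its norm in $C([0,1];X)$ is at most $2^{-j}$. Hence $\psi^j-\psi$ converges in $C([0,1];X)$. The limit $\psi^\infty$ of $\psi^j$ belongs to $C([0,1];H^1)$, and it satisfies $\psi^\infty(0)=\psi_0$ and $\psi^\infty(1)\in X$. It solves \eqref{e.main} on each interval $[t_j,1]$. The right-hand side of the equation is continuous on $[0,1]$ with values in $H^{-1}$, so $\psi^\infty$ is a solution on $[0,1]$. \qed

\subsection{Exact controllability}\label{s.exact}

Fix $T>0$ and $a,b\in X$ with $\widehat b(0)\ne0$. We call a configuration $(z,r,\mu,\chi)$ \emph{exact} if the pair $(\mu,\chi)$ is exact in the sense of Subsection~\ref{s.simple}. The following lemma takes the place of the topological argument of \cite{DG}.

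\begin{Lemm}\label{l.exact}
Let $(z,r,\mu,\chi)$ be an exact configuration, and let $\varepsilon>0$. There is an exact configuration $(z',r/2,\mu',\chi')$ such that
\[
|z'-z|\le\tfrac32r,\qquad\sup_{t\in[0,T]}\|U_{\mu'}(t)-U_\mu(t)\|_{\Lin(X)}\le\varepsilon .
\]
\end{Lemm}

\begin{proof}
Let $(z_n,r/2,\nu_n,\chi_n)$ be the sequence given by Lemma~\ref{l.split}. Write $F=F_{\mu,\chi}$ and $F_n=F_{\nu_n,\chi_n}$. In this proof, constants do not depend on $n$.

\step{1. Convergence of the endpoint maps.} Let $g\in C([0,T];\A^1)$ be a scalar function. By \eqref{e.phi}, the $k$th Fourier coefficient of $\div(g\phi_h)$ is
\[
\sum_{l\neq0} ik\cdot\big(\alpha_le^{-i|l|^2t}+\alpha'_le^{i|l|^2t}\big)\,\widehat g(t,k-l).
\]
Multiplying a function by $e^{\pm i|l|^2t}$ does not change its seminorm $[\,\cdot\,]$. Since $|k|\le\langle l\rangle\langle k-l\rangle$, we obtain
\begin{equation}\label{e.prod}
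\osc{\div(g\phi_h)}0\le C\osc g1\|h\|_X,\qquad
\|\div(g\phi_h)\|_{L^1\A^0}\le C\|g\|_{L^1\A^1}\|h\|_X .
\end{equation}
By \eqref{e.split1} and the second inequality, the affine maps $h\mapsto\nu_n-\div(\chi_n\phi_h)$ are bounded in $L^1\A^0$ on the unit ball of $X_0$, uniformly in $n$. Hence the second derivatives of $F_n$ and $F$ are bounded on this ball by a constant $C$. By Lemma~\ref{l.stab}, \eqref{e.split2} and the first inequality with $g=\chi_n-\chi$,
\[
\varepsilon_n:=\sup_{\|h\|_X\le1}\|F_n(h)-F(h)\|_X\longrightarrow0 .
\]
Taylor's formula gives $\|DF_n(0)-DF(0)\|\le2\varepsilon_n/s+Cs$ for every $s\in(0,1]$. It follows that $DF_n(0)\to DF(0)$ in operator norm.

\step{2. Correction of the final state.} Let $A=DF(0)^{-1}$. By the first step, there is $s_0>0$ such that, for $n$ large,
\[
\|\Id-A\,DF_n(h)\|\le\tfrac12\qquad\text{whenever }\|h\|_X\le s_0 .
\]
Moreover $F_n(0)\to F(0)=0$. So, for $n$ large, $h\mapsto h-AF_n(h)$ is a contraction of this ball into itself. Its fixed point $h_n$ satisfies
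\[
F_n(h_n)=0,\qquad\|h_n\|_X\le2\|A\|\,\varepsilon_n,
\]
and $DF_n(h_n)$ is invertible.

\step{3. The new configuration.} Put $\mu_n:=\nu_n-\div(\chi_n\phi_{h_n})$. It is real, continuous in time with values in $\A^0$, and has mean one. By \eqref{e.phi} and \eqref{e.split1},
\[
|\div(\chi_n\phi_{h_n})|\le CK'\|h_n\|_X\,\nu_n\qquad\text{on }[0,T]\times\T^d .
\]
Hence $\nu_n/2\le\mu_n\le3\nu_n/2$ for $n$ large. Thus $\mu_n$ is a cloud carried by $B(z_n,r/2)$, and $|\chi_n|+|\nabla\chi_n|\le2K'\mu_n$. So $(z_n,r/2,\mu_n,\chi_n)$ is a configuration. It is exact, because $F_{\mu_n,\chi_n}(h)=F_n(h_n+h)$.

Finally, \eqref{e.split1}, \eqref{e.split2} and \eqref{e.prod} show that $\mu_n$ is bounded in $L^1\A^0$ and that $\osc{\mu_n-\mu}0\to0$. By Lemma~\ref{l.stab}, this configuration has the required properties for $n$ large enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.local}]
Take $\delta$ and $\mu$ from Proposition~\ref{p.local}. Since $\mu\ge1/2$, the quadruple $(0,\pi\sqrt d,\mu,1)$ is an exact configuration. Repeated use of Lemma~\ref{l.exact} gives a sequence of exact configurations which satisfies \eqref{e.cauchy}, with $r=\pi\sqrt d$ and $\varepsilon=1$. Let $y$ and $U^y$ be the limits given by Lemma~\ref{l.limit}.

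For every $j$ we have $U_{\mu^j}(T)a\in\C b$. Hence $U^y(T)a\in\C b$. Both $U^y(T)a$ and $b$ have unit $L^2$ norm, so they differ by a phase factor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
As in \cite{Nersesyan}, we combine the approximate result, the local result and time reversal.

\step{1. Controllability up to a phase.} Let $\delta$ be given by Theorem~\ref{t.local} for the time $1$. The set $D(\Ham^M)\cup X$ and the norm of $X$ are invariant under complex conjugation. By Proposition~\ref{p.reach}, we can steer $\psi_0$ to a state $e^{i\beta}a$, and $\overline{\psi_1}$ to a state $e^{i\beta'}\overline b$, where $a$ and $b$ are within $\delta$ of $1$ in $X$.

If $\psi$ solves \eqref{e.main} on $[0,T]$ with the path $y$, then $\overline\psi(T-\cdot)$ solves it with the path $y(T-\cdot)$. So we can steer $e^{-i\beta'}b$ to $\psi_1$. By Theorem~\ref{t.local}, we can steer $a$ to $b$ up to a phase. The equation is linear, so the concatenation of the three paths steers $\psi_0$ to $\psi_1$ up to a phase. This conclusion does not depend on the normalization $\widehat V(0)=0$, which we now drop.

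\step{2. Adjustment of the phase.} Let $\varphi$ be a normalized eigenfunction of $\Ham$ with eigenvalue $\lambda\ne0$. It belongs to $D(\Ham^M)$. By the first step, one path steers $\psi_0$ to $e^{i\beta_1}\varphi$, and another one steers $\varphi$ to $e^{i\beta_2}\psi_1$. Between the two, we keep $y=0$ during a time $\tau\ge0$ such that $\lambda\tau\equiv\beta_1+\beta_2$ modulo $2\pi$. This multiplies the state by $e^{-i\lambda\tau}$. The final state is then $\psi_1$.
\end{proof}

\end{document}
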